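# The Hausdorff Dimension of Julia Sets at the Boundary of Hyperbolicity

Claude

*Autonomous unpublished manuscript*

## First-order asymptotics at every Collet–Eckmann parameter

### Abstract

Let $c_0$ be a Collet–Eckmann parameter of the family $z^\gamma+c$, and let $d$ be the Hausdorff dimension of its Julia set. We compute the leading term of the change in dimension when $c_0$ is replaced by $c_0+\varepsilon$. It is an explicit multiple of a Riesz potential of the conformal measure. The formula is a lower bound for all small complex $\varepsilon$, and it is an equality on a set of hyperbolic parameters of density one. In both cases the error is smaller by a power of $|\varepsilon|$. Consequently, the largest loss of dimension within distance $R$ of $c_0$ is $R^{d/\gamma+o(1)}$. The results apply at all Misiurewicz parameters, at almost every boundary point of the Mandelbrot set for harmonic measure, and at almost every non-hyperbolic real quadratic parameter. The known square root laws at $c_0=-2$ are the case $d=1$, $\gamma=2$.

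### Contents

§1 Introduction

§2 Collet–Eckmann Mappings

§3 The Induced Operator

§4 Asymptotics Of The Dimension

## §1 Introduction

The Julia set of $z^2-2$ is the segment $[-2,2]$. When the parameter is pushed a distance $\varepsilon$ to the left, the critical point escapes and the segment breaks into a Cantor set. Jiang [J] found that the dimension drops by an amount of order $\sqrt\varepsilon$. For real families with a critical point of order $\gamma$ he showed that the gaps have relative size $\varepsilon^{1/\gamma}$, and Fan, Jiang and Wu [FJW] proved that the loss of dimension has the same order.

The parameter $-2$ is now well understood. Jaksztas [Ja] computed the asymptotics of the derivative of the dimension in every direction that leaves the Mandelbrot set. Inside the Mandelbrot set, Dobbs, Graczyk and Mihalache [DGM2] proved the sharp lower bound $1+(\Omega-o(1))\sqrt{|c+2|}$, where
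$$\Omega=\frac{\sqrt{2/3}}{\pi\log2}.$$
They showed that it is attained when the critical orbit keeps a fixed distance from $0$. For a large set of real Collet–Eckmann parameters they obtained an upper bound with an extra logarithm [DGM1].

These results start from a Julia set which is a segment. At other Collet–Eckmann parameters the known results concern continuity. Rivera-Letelier [RL] proved that the dimension converges in a wide approach region when the critical point is non-recurrent. Graczyk and Smirnov [GSm2] proved convergence under uniform summability, and along almost every external ray. We know of no earlier rate of convergence at a Collet–Eckmann parameter other than $-2$. In this paper we find the rate and the leading term at all of them.

Fix an integer $\gamma\ge2$ and let $f_c(z)=z^\gamma+c$. We write $K_c$ for the filled Julia set, $J_c$ for the Julia set, $HD(c)$ for the Hausdorff dimension of $J_c$, and $\mathcal M=\{c:0\in K_c\}$. For $A\ge1$ and $\lambda>1$ let
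$$\mathcal{CE}(A,\lambda)=\{c\in\mathbb C:\ |(f_c^n)'(c)|\ge A^{-1}\lambda^n\text{ for all }n\ge0\}.$$
A **Collet–Eckmann parameter** is a point of $\mathcal M$ lying in one of these sets. No condition is placed on the recurrence of the critical point.

Suppose $c_0$ is such a parameter. Put $f=f_{c_0}$, $J=J_{c_0}$ and
$$d=HD(c_0),\qquad \alpha=d/\gamma,\qquad s=d-\alpha .$$
Let $\nu$ be the $d$-conformal probability measure of $f$, and let $\mu$ be the invariant probability measure absolutely continuous with respect to $\nu$. Define
$$\tau=\sum_{n\ge0}\frac1{(f^n)'(c_0)},\qquad \chi=\int\log|f'|\,d\mu,\qquad \rho=\lim_{R\to0}\frac{\mu(B(0,R))}{\nu(B(0,R))},\qquad \kappa=\frac{\gamma^{1-d}\rho}{\chi}.$$
We will see that $\rho$ exists and that $0<\kappa<\infty$. The **potential** of $f$ is
$$U(v)=\int\Big(\frac1{|w-c_0-v|^{s}}-\frac1{|w-c_0|^{s}}\Big)\,d\nu(w).$$
It is Hölder continuous with every exponent less than $\alpha$.

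**Theorem A.** *Suppose $c_0$ is a Collet–Eckmann parameter.*

*(1) There are $C,\delta>0$ such that for all small complex $\varepsilon$,*
$$HD(c_0+\varepsilon)\ge d+\kappa U(\tau\varepsilon)-C|\varepsilon|^{\alpha+\delta}.$$

*(2) For any $A$ and $\lambda$ there is $\delta>0$ such that, as $\varepsilon\to0$ with $c_0+\varepsilon\in\mathcal{CE}(A,\lambda)$,*
$$HD(c_0+\varepsilon)=d+\kappa U(\tau\varepsilon)+O(|\varepsilon|^{\alpha+\delta}).\tag{EQ 1.1}$$

*(3) There are $\eta,\delta>0$ such that (EQ 1.1) holds as $\varepsilon\to0$ with $\operatorname{dist}(c_0+\varepsilon,\mathcal M)\ge|\varepsilon|^{1+\eta}$. The points of $B(c_0,R)$ which violate this inequality have area $O(R^{2+\delta})$.*

We call the parameters $c_0+\varepsilon\neq c_0$ satisfying the inequality in (3) **good**. Their Julia sets are hyperbolic Cantor sets. Equality cannot hold in (1) for all $\varepsilon$: for $\gamma=2$, parameters with $HD(c)=2$ are dense in $\partial\mathcal M$ [Sh].

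The leading term never degenerates, and so the exponent $1/\gamma$ of the interval case becomes $d/\gamma$.

**Theorem B.** *Suppose $c_0$ is a Collet–Eckmann parameter. For some $\delta>0$, as $R\to0$,*
$$\inf_{|\varepsilon|\le R}HD(c_0+\varepsilon)=d+\kappa\min_{|v|\le|\tau|R}U(v)+O(R^{\alpha+\delta})=d-R^{\,d/\gamma+o(1)}.$$

At a Misiurewicz parameter the dimension has a scaling function, which lives on a torus.

**Theorem C.** *Suppose $0$ is strictly preperiodic for $f$ and falls on a cycle with multiplier $\Theta$. There is a continuous function $S$ on $\mathbb C\setminus\{0\}$, with $S(\Theta\varepsilon)=S(\varepsilon)$ and $\min S<0$, such that for some $\delta>0$,*
$$\kappa U(\tau\varepsilon)=|\varepsilon|^{\alpha}S(\varepsilon)+O(|\varepsilon|^{\alpha+\delta}).$$
*In particular, the loss of dimension in Theorem B is comparable to $R^{d/\gamma}$.*

The formula can also be differentiated.

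**Theorem D.** *Suppose $c_0$ is a Collet–Eckmann parameter. There are $\eta',\delta>0$ such that, as $\varepsilon\to0$ with $\operatorname{dist}(c_0+\tau\varepsilon,J)\ge|\varepsilon|^{1+\eta'}$,*
$$\nabla_\varepsilon HD(c_0+\varepsilon)=\kappa\nabla_\varepsilon\big(U(\tau\varepsilon)\big)+O(|\varepsilon|^{\alpha-1+\delta}).$$

Two corollaries describe typical parameters. For $c\notin\mathcal M$ let $B_c=B(c,\tfrac12\operatorname{dist}(c,\mathcal M))$.

**Corollary 1.** *For almost every external ray of $\mathcal M$, with landing point $c_0$, the formula (EQ 1.1) holds on $B_c$ as $c\to c_0$ along the ray, and*
$$\sup_{B_c}|HD-HD(c_0)|=|c-c_0|^{HD(c_0)/\gamma+o(1)}.$$

**Corollary 2.** *Let $\gamma=2$. For Lebesgue almost every non-hyperbolic $c_0\in[-2,1/4]$, the formula (EQ 1.1) holds along a set of real parameters of density one at $c_0$.*

At $-2$ we recover the results quoted above with a power error term. We also get the exact asymptotics along uniformly Collet–Eckmann parameters, such as those of Benedicks and Carleson [BC].

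**Proposition 1.** *Let $\gamma=2$, $c_0=-2$ and $\varepsilon=|\varepsilon|e^{\pm i\theta}$ with $0\le\theta\le\pi$. Then*
$$\kappa U(\tau\varepsilon)=\Omega\sqrt{|\varepsilon|}\Big(\cos\theta-\tfrac12\sqrt{\sin\theta}\int_\theta^\pi\sqrt{\sin u}\,du\Big)+O(|\varepsilon|).$$
*For $c\in\mathcal M\cap\mathcal{CE}(A,\lambda)$ we have $HD(c)=1+\Omega\sqrt{|c+2|}+O(|c+2|^{1/2+\delta})$ as $c\to-2$.*

The proof uses a singular metric, as [J] does, but the singularity is placed at the critical point. In this metric a suitably induced mapping expands. Its transfer operator acts on a function space which does not depend on $c$, so the perturbed eigenvalue equation can be integrated against the unperturbed measure $\nu$. This integral produces $U$.

Several tools are borrowed. Lemma 1 is a form of the binding argument of [BC] and [BLS]. Towers for transfer operators come from [BV], and smooth cutoffs on them from [BS]. Truncated towers were combined with the Keller–Liverani theorem in [BBS] to study invariant measures of unimodal maps. Lemma A4 is a one-sided form of the similarity between $\mathcal M$ and $J$ studied in [T], [RL] and [GSw2].

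## §2 Collet–Eckmann Mappings

Fix $A$ and $\lambda$ with $c_0\in\mathcal{CE}(A,\lambda)$. In Theorem A(2) this can be arranged by increasing $A$ and decreasing $\lambda$. Unless stated otherwise, $c=c_0+\varepsilon$ with $\varepsilon$ small.

The letters $C$ and $\delta$ denote positive constants which do not depend on $\varepsilon$ and may change from line to line. The number $\sigma>0$ may be taken as small as we wish, and $C$ may depend on it.

Let $X=\overline{B(0,3)}$. Since $|c|\le5/2$, we have $|f_c(z)|>2|z|$ for $|z|\ge3$. Hence $f_c^{-1}(X)$ lies in the interior of $X$.

### §2.1 Known results

Recall that a probability measure $m$ on $J_c$ is **$t$-conformal** if $m(f_c(E))=\int_E|f_c'|^t\,dm$ whenever $f_c$ is injective on $E$. Its support is all of $J_c$. We use the following results.

**(K1)** We have $K_{c_0}=J$ and $1\le d<2$. There are $r_*>0$ and $\lambda_*>1$ such that every component of $f^{-n}(B(x,r_*))$, for $x\in J$, has diameter at most $\lambda_*^{-n}$ ([GSm1], [PRo], [PRS]).

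**(K2)** The measures $\nu$ and $\mu$ exist and are unique, $\nu$ has no atoms, and $\chi>0$ ([PRL], [PRS]).

**(K3)** For every $\sigma>0$, all small $r$ and all $x\in J$, we have $r^{d+\sigma}\le\nu(B(x,r))\le r^{d-\sigma}$ ([LS], [RS]).

**(K4)** $\tau\ne0$ ([L]).

**(K5)** Every $f_c$ has a conformal measure of exponent at most $HD(c)$. If $c\notin\mathcal M$, it has a non-atomic one of exponent $HD(c)$ (see [PU]).

Notice that $0<\alpha<1$. Summing (K3) over dyadic annuli gives, for all $x\in\mathbb C$ and $r>0$,
$$\int_{|w-x|\le r}\frac{d\nu(w)}{|w-x|^{s}}\le Cr^{\alpha-\sigma},\qquad \int_{|w-x|\ge r}\frac{d\nu(w)}{|w-x|^{s+1}}\le Cr^{\alpha-1-\sigma}.\tag{EQ 2.1}$$
Splitting the integral at distance $2|v-v'|$ from $c_0+v$, we get
$$|U(v)-U(v')|\le C|v-v'|^{\alpha-\sigma}.\tag{EQ 2.2}$$

Let $0<\eta\le1$. By (K3), an $R^{1+\eta}$-separated subset of $J\cap B(c_0,CR)$ has $O(R^{d-\sigma-(1+\eta)(d+\sigma)})$ points. So for every fixed $C$,
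$$\operatorname{area}\{x\in B(c_0,CR):\operatorname{dist}(x,J)\le CR^{1+\eta}\}=O(R^{2+\eta(2-d)-3\sigma}).\tag{EQ 2.3}$$

### §2.2 A uniform distortion lemma

**Lemma 1.** *There are $a\in(0,1)$, $\bar r>0$ and $C$, depending only on $A,\lambda,\gamma$, with the following property. Suppose $b\in\mathcal{CE}(A,\lambda)$, $|b|\le5/2$ and $0<r\le\bar r$. Put $b_j=f_b^j(0)$ and $D_j=(f_b^j)'(b)$. There is a positive integer $k=k(b,r)\le C\log(1/r)$ such that, with $\ell=r|D_{k-1}|$, the following hold for all $c,w\in B(b,r)$.*

*(a) For $1\le j<k$,*
$$\Big|\frac{(f_c^j)'(w)}{D_j}-1\Big|\le\frac1{100},\qquad |f_c^{j-1}(w)-b_j|\le\frac{|b_j|}2,\qquad r|D_{j-1}|\le|b_j|.$$

*(b) $\ell\ge r^{1/\gamma-a}$, $\ |b_k|\le Ck^2\ell$, and $|f_c^{k-1}(w)-b_k|\le C\ell$.*

*(c) $\sum_{j=0}^{k-1}1/(f_c^j)'(w)=\sum_{j\ge0}1/D_j+O(r^a)$.*

By (a), $f_c^{k-1}$ is univalent on $B(b,r)$.

*Proof.* Let $Q_j=|D_{j-1}/b_j|$. Since $D_j=\gamma b_j^{\gamma-1}D_{j-1}$,
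$$\gamma|D_{j-1}|^\gamma=|D_j|\,Q_j^{\gamma-1}.\tag{EQ 2.4}$$
As long as $b_1,\dots,b_{j-1}\in X$, we have $|b_j|\le C$ and $|D_{j-1}|\le C^j$, and hence $C^{-1}\lambda^j\le Q_j\le C^j$. Once $|b_j|>3$, the ratio $Q_{j+1}/Q_j=\gamma|b_j|^\gamma/|b_{j+1}|$ lies between $3/2$ and $2\gamma$. So $Q_j$ always lies between two growing exponentials.

Fix a small $\theta>0$ and let $k$ be the least integer with $k^2rQ_k\ge\theta$. Then $k$ is comparable to $\log(1/r)$.

Let $e_j=f_c^{j-1}(w)-b_j$ and $C_1=2A\sum_{j\ge0}\lambda^{-j}$. We claim that $|e_j|\le C_1r|D_{j-1}|$ for $j\le k$. If this holds for some $j<k$, then $|e_j/b_j|\le C_1rQ_j\le C_1\theta/j^2$. From $e_{j+1}=(b_j+e_j)^\gamma-b_j^\gamma+c-b$ we get
$$\frac{|e_{j+1}|}{|D_j|}\le\Big(1+\frac{C\theta}{j^2}\Big)\frac{|e_j|}{|D_{j-1}|}+\frac r{|D_j|}.$$
Choose $\theta$ so that $\prod(1+C\theta/j^2)\le2$. The claim follows by induction.

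For $j<k$ we now have
$$(f_c^j)'(w)/D_j=\prod_{i\le j}(1+e_i/b_i)^{\gamma-1}=1+O(\min(\theta,rC^j)).$$
This proves (a) for small $\theta$. It also proves (c), because $\sum_j\lambda^{-j}\min(1,rC^j)+\lambda^{-k}=O(r^a)$ for small $a$.

Finally, (EQ 2.4) gives
$$\gamma\ell^\gamma=r|D_k|(rQ_k)^{\gamma-1}\ge C^{-1}r\lambda^kk^{-2\gamma}.$$
So $\ell\ge r^{1/\gamma-a}$ if $a$ and $\bar r$ are small. The rest of (b) follows from the definition of $k$ and the claim. *QED.*

We decrease $\bar r$ so that $\bar r^{-a}\ge2$. The chain rule gives
$$\partial_cf_c^n(z)=(f_c^n)'(z)\sum_{j=1}^n\frac1{(f_c^j)'(z)}.\tag{EQ 2.5}$$

**Lemma 2.** *Suppose $k=k(c_0,r)$ and $|\varepsilon|/r$ is small. There is a holomorphic $h:B(c_0,r/2)\to B(c_0,r)$ such that $f_c^{k-1}\circ h=f^{k-1}$ and*
$$h(w)-c=w-c_0-\tau\varepsilon+O(|\varepsilon|r^a).$$
*Moreover, $h'=1+O(r^a)$ on $B(c_0,r/4)$, and $h(B(c_0,r/4))\supset B(c,r/8)$.*

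*Proof.* Move the parameter $c'$ along the segment from $c_0$ to $c$. Move the point $h$, starting from $w$, so that $f_{c'}^{k-1}(h)$ stays constant. By (EQ 2.5) and Lemma 1(c), $dh/dc'=1-\tau+O(r^a)$ while $h\in B(c_0,r)$. So $h$ does not leave this disc, and integration gives the formula. The last two assertions follow from Cauchy's estimate and Rouché's theorem. *QED.*

### §2.3 A metric with a singularity at the critical point

For a small $\beta>0$, the **singular metric** is $|z|^{\beta-1}|dz|$. We write $\operatorname{dist}_\beta$ for its distance. The derivative of $f_c^k$ in this metric has norm
$$\|Df_c^k(z)\|=|(f_c^k)'(z)|\,\big(|z|/|f_c^k(z)|\big)^{1-\beta}.$$
We allow the value $+\infty$ when $f_c^k(z)=0$ and $(f_c^k)'(z)\ne0$.

In the setting of Lemma 1, suppose $f_c(z)\in B(b,r)$ and $q=|z|^\gamma/r\in(0,1]$. By (a) and (b), $|(f_c^k)'(z)|\ge qr^{-a}$ and $|z(f_c^k)'(z)|\ge q|f_c^k(z)|/(Ck^2)$. Taking the geometric mean with weights $\beta$ and $1-\beta$, we obtain
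$$|(f_c^k)'(z)|\ge q\,r^{-a},\qquad \|Df_c^k(z)\|\ge q\,r^{-a\beta/2}.\tag{EQ 2.6}$$
The second inequality requires $r$ to be small in terms of $\beta$.

**Lemma 3.** *If $\beta$ is small enough, then for every $z\ne0$ there is $k\ge1$ with $(f^k)'(z)\ne0$ and $\|Df^k(z)\|>2$.*

*Proof.* Let $z_j=f^j(z)$. If some $z_k=0$, take the first such $k$. Otherwise put $Q_j=|(f^j)'(z)/z_j|$. If $z$ escapes, then eventually $Q_{j+1}\ge\frac32Q_j$, and $\|Df^j(z)\|\to\infty$.

Suppose now that $z\in J$ and $\|Df^j(z)\|\le2$ for all $j$. Cut the orbit into consecutive blocks. A block starting at time $j$ has length $k(c_0,2|z_j|^\gamma)$ if $2|z_j|^\gamma\le\bar r$, and length one otherwise. By (EQ 2.6), the derivative along a block of the first kind is at least one. Hence $|(f^j)'(z)|\ge L^{-j}$ at the start of each block, where $L>1$ depends neither on $\beta$ nor on $z$.

Our assumption says that $Q_j^{1-\beta}|(f^j)'(z)|^\beta\le2|z|^{\beta-1}$. So $Q_j\le C_zL^{2\beta j}$ at the start of each block. Within a block, $Q_j$ is at most a constant times its starting value, by Lemma 1(a). Therefore
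$$\Sigma_n=\sum_{j\le n}Q_j\le C_z\,nL^{2\beta n}.$$

Let $|z'-z|\le\theta/\Sigma_n$ with $\theta$ small, and put $e_j=f^j(z')-z_j$. From $e_{j+1}=f'(z_j)e_j(1+O(|e_j/z_j|))$ we get by induction that $|e_j/z_j|\le2|e_0|Q_j$ for $j\le n$. In particular $|e_n|\le6\theta<r_*$. Then (K1) gives $\theta/\Sigma_n\le\lambda_*^{-n}$ for all $n$. This is impossible if $L^{2\beta}<\lambda_*$. *QED.*

From now on we fix such a $\beta\le a/4$, and we set $\eta=a\beta/(20\gamma)$.

## §3 The Induced Operator

### §3.1 The definition of the operator

Choose a smooth $\zeta\ge0$, supported in $[1/2,2]$, such that the functions $\zeta_n(z)=\zeta(2^n|z|)$, $n\in\mathbb Z$, have sum one on $\mathbb C\setminus\{0\}$. Put
$$Z_n=\{2^{-n-1}\le|z|\le2^{1-n}\},\qquad \hat Z_n=\{2^{-n-2}\le|z|\le2^{2-n}\},\qquad r_n=2^{(4-n)\gamma}.$$
On $\hat Z_n$ we have $2^{-6\gamma}\le|z|^\gamma/r_n\le1/16$. Fix $n_0$ so large that for $n\ge n_0$, (EQ 2.6) applies with $r=r_n$ and $2^{-6\gamma}r_n^{-a\beta/2}\ge100/\beta$.

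By Lemma 3 and compactness, we can write $1-\sum_{n\ge n_0}\zeta_n$ on $X\setminus\{0\}$ as a finite sum of smooth functions $\zeta_i\ge0$ with the following property. Each is supported in a small closed disc $Z_i$, whose double $\hat Z_i$ avoids $0$. There is a time $k_i$ such that, for all $c$ near $c_0$, the map $f_c^{k_i}$ is univalent on $\hat Z_i$ and $\|Df_c^{k_i}\|\ge2$ there.

We call these discs and the annuli $Z_n$, $n\ge n_0$, the **pieces**. The index $i$ will run over all pieces, and $n$ over the annuli.

Let $N$ be the largest $n$ with $r_n\ge|\varepsilon|^{1-\eta}$, and $N'$ the largest with $r_n\ge|\varepsilon|^{1+\eta}$. From now on
$$r=r_N\asymp|\varepsilon|^{1-\eta}.$$
There are three kinds of pieces.

1. The **outer** pieces are the discs and the annuli with $n\le N$. For these annuli, $k_n=k(c_0,r_n)$.
2. The **middle** annuli are those with $N<n\le N'$. They all have the same time $k_n=k_N$.
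3. The **inner** annuli are those with $n>N'$. If $c\in\mathcal{CE}(A,\lambda)$, we put $k_n=k(c,r_n)$. Otherwise we discard them.

When $\varepsilon=0$, all pieces are outer.

On a middle annulus, (EQ 2.6) applies with $q\ge r^{3\eta}$. It follows that $\|Df_c^{k_i}\|\ge2$ on every retained piece. On every retained annulus $Z_n$, the map $f_c^{k_n}$ is at most $\gamma$-to-one, and
$$|(f_c^{k_n})'|\ge r_n^{-a/2},\qquad \big|\nabla\log|(f_c^{k_n})'(z)|\big|\le C/|z|.\tag{EQ 3.1}$$
The last bound comes from Lemma 1(a) and Cauchy's estimate.

For $w\in X$ define
$$T_i\phi(w)=\sum_{z\in Z_i,\ f_c^{k_i}(z)=w}\zeta_i(z)\phi(z)\,|(f_c^{k_i})'(z)|^{-t}.$$
The **induced operator** $\mathcal P_{c,t}$ is the sum of the $T_i$ over the retained pieces. Write $\mathcal P_0=\mathcal P_{c_0,d}$. If $m$ is $t$-conformal for $f_c$, then
$$\int T_i\phi\,dm=\int\zeta_i\phi\,dm.\tag{EQ 3.2}$$
In particular, $\mathcal P_0$ preserves integrals with respect to $\nu$.

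Let $g_\phi(z)=|z|^{1-\beta}|\nabla\phi(z)|$. Let $\mathcal B$ be the space of continuous functions on $X$, locally Lipschitz away from $0$, for which $\|\phi\|=\|\phi\|_\infty+\|g_\phi\|_\infty$ is finite. Such functions are $\beta$-Hölder with constant $C\|\phi\|$, and the unit ball of $\mathcal B$ is compact in $C(X)$.

**Lemma 4.** *Suppose $t\in\mathbb C$ and $|t-d|\le1/2$.*

*(a) On $C(X)$, the operator $\mathcal P_{c,t}$ is uniformly bounded and holomorphic in $t$. Moreover,*
$$\|(\mathcal P_{c,t}-\mathcal P_{c_0,t})\phi\|_\infty\le C|\varepsilon|^\eta\|\phi\|.$$

*(b) For real $t$ and $\mathcal P=\mathcal P_{c,t}$, we have $g_{\mathcal P\phi}\le\frac12\mathcal Pg_\phi+C\|\phi\|_\infty$ almost everywhere.*

*(c) For $t=d$ and $\|\phi\|\le1$, the integral $\int(T_i\phi-\zeta_i\phi)\,d\nu$ is $O(|\varepsilon|)$ for a disc, $O(|\varepsilon|r_n^{\alpha-1-\sigma})$ for an outer annulus, and $O(r_n^{\alpha-\sigma})$ for an inner annulus. Here $T_n=0$ if the annulus is discarded.*

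*Proof.* Since $\operatorname{Re}t\ge1/2$, (EQ 3.1) gives $\|T_n\phi\|_\infty\le\gamma r_n^{a/4}\|\phi\|_\infty$. This proves the first assertion of (a).

For (b), differentiate $T_i\phi$ and use $\|Df_c^{k_i}\|\ge2$. The derivative of $\phi$ contributes at most $\frac12T_ig_\phi$. The derivative of the other factors contributes at most $C\|\phi\|_\infty$ for a disc, and $Cr_n^{a/4-\beta/\gamma}\|\phi\|_\infty$ for an annulus. These bounds are summable.

Next take an outer piece and fix $w$. Let the parameter run along the segment from $c_0$ to $c$. By (EQ 2.5) and Lemma 1(c), a preimage $z\in\hat Z_i$ of $w$ moves with speed
$$|dz/dc|\le C|z|^{1-\gamma}.\tag{EQ 3.3}$$
So for a disc, $T_i\phi(w)$ changes by $O(|\varepsilon|\,\|\phi\|)$.

For an outer annulus, the speed is at most $C|z|/r_n$. The derivative of $\log|(f_c^{k_n})'(z)|$ in $c$ is $O(1/r_n)$ by Cauchy's estimate. Also $|(f_c^{k_n})'|\asymp2^n\ell$, where $\ell$ is the number in Lemma 1. Hence $T_n\phi(w)$ changes by at most
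$$C(|\varepsilon|/r_n)(2^n\ell)^{-\operatorname{Re}t}\|\phi\|.$$
The sum over $n\le N$ is $O(|\varepsilon|/r)\|\phi\|$. In both operators, the annuli with $n>N$ have total norm $O(r^{a/4})$ on $C(X)$. This proves (a).

Throughout this motion, $T_n\phi$ is supported in the disc $B(b_{k_n},C\ell)$ of Lemma 1(b). By (K3) and the inequality $2^n\ell\ge1$,
$$(2^n\ell)^{-d}\,\nu(B(b_{k_n},C\ell))\le Cr_n^{\alpha-\sigma}.$$
At $c_0$ the integral in (c) vanishes by (EQ 3.2), so (c) follows for outer pieces. For an inner annulus, the last display with $b=c$ bounds $\int|T_n\phi|\,d\nu$, and (K3) bounds $\int\zeta_n\,d\nu$. *QED.*

### §3.2 The leading eigenvalue

Let $t$ be real, $\mathcal P=\mathcal P_{c,t}$ and $p_n=\|\mathcal P^n1\|_\infty$. Let $\Lambda(c,t)=\lim p_n^{1/n}$, the spectral radius of $\mathcal P$ on $C(X)$. Iterating Lemma 4(b) gives
$$\|g_{\mathcal P^n\phi}\|_\infty\le2^{-n}p_n\|g_\phi\|_\infty+C\sum_{j<n}2^{-j}p_j\,p_{n-1-j}\,\|\phi\|_\infty.\tag{EQ 3.4}$$
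So $\Lambda$ is also the spectral radius on $\mathcal B$. By Hennion's theorem [H], the essential spectral radius on $\mathcal B$ is at most $\Lambda/2$.

If $\Lambda>0$, then $\Lambda$ has a nonnegative eigenfunction in $\mathcal B$. Indeed, the spectral radius of a positive operator on $C(X)$ belongs to its spectrum. So the nonnegative functions $(x-\mathcal P)^{-1}1$ are unbounded as $x\downarrow\Lambda$. Thus $\Lambda$ is a pole of this $\mathcal B$-valued meromorphic function, and the leading Laurent coefficient is the required eigenfunction.

**Lemma 5.** *We have $\Lambda(c_0,d)=1$, and this eigenvalue of $\mathcal P_0$ is algebraically simple. It has an eigenfunction $\phi_0\ge0$ with $\int\phi_0\,d\nu=1$. The limit $\rho$ exists, and for some $m_0\in(0,\infty)$,*
$$\phi_0(0)=m_0\rho>0,\qquad \frac{\partial}{\partial t}\Big|_{t=d}\int\mathcal P_{c_0,t}\phi_0\,d\nu=-m_0\chi .$$

*Proof.* Put $\Lambda=\Lambda(c_0,d)$. Since $\int\mathcal P_0^n1\,d\nu=1$, we have $\Lambda\ge1$.

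Suppose $\psi\in\mathcal B$ satisfies $\mathcal P_0\psi=\Lambda\psi$ and vanishes on $J$. By (K1), $f^{-n}(X)$ lies within distance $C\lambda_*^{-n}$ of $J$. Hence $\Lambda^n|\psi|\le Cp_n\lambda_*^{-\beta n}$, and so $\psi=0$. A nonnegative eigenfunction $\phi_0$ therefore has positive integral, which we normalize to one. Integrating the eigenvalue equation gives $\Lambda=1$.

Let $\mathcal L\phi(w)=\sum_{f(z)=w}\phi(z)|f'(z)|^{-d}$. Suppose $\phi\ge0$ is continuous and $\mathcal P_0\phi=\phi$ on $J$. Define a function from $J$ to $[0,\infty]$ by
$$\hat\phi=\phi+\sum_i\sum_{1\le j<k_i}\mathcal L^j(\zeta_i\phi).$$
Then $\mathcal L\hat\phi=\hat\phi$ on $J\setminus\{c_0\}$. Also $\hat\phi(0)=\phi(0)$, because $0\notin f^j(Z_i)$ for $j<k_i$. The backward orbit of $0$ avoids $c_0$, so $\phi(0)=\mathcal L^n\hat\phi(0)\ge\mathcal L^n\phi(0)$ for all $n$. This backward orbit is dense in $J$. Hence $\phi(0)>0$ unless $\phi$ vanishes on $J$. In particular $\phi_0(0)>0$.

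Now let $\psi\in\mathcal B$ be real, with $\mathcal P_0\psi=\psi$ and $\psi(0)=0$. We have $\mathcal P_0|\psi|\ge|\psi|$, and both sides have the same integral, so they agree on $J$. By the last two paragraphs, $\psi=0$. Thus the eigenspace is one-dimensional. The equation $\mathcal P_0\psi-\psi=\phi_0$ has no solution, as we see by integrating it. So the eigenvalue is simple.

By (K3) and the bound $k_n\le Cn$, the number $m_0=\int\hat\phi_0\,d\nu=\sum_i k_i\int\zeta_i\phi_0\,d\nu$ is finite. By (K2), $\hat\phi_0\nu=m_0\mu$. Since $\log|f'|$ is bounded above on $J$, we may rearrange to get
$$\sum_i\int\zeta_i\phi_0\log|(f^{k_i})'|\,d\nu=\int\hat\phi_0\log|f'|\,d\nu=m_0\chi.$$
This is the formula for the derivative.

It remains to show that $\int_{B(0,R)}(\hat\phi_0-\phi_0)\,d\nu=o(\nu(B(0,R)))$. For small $R$ the discs contribute nothing. Suppose $f^j(Z_n)$ meets $B(0,R)$, with $1\le j<k_n$. By Lemma 1(a),
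$$|b_j|\le2R,\qquad r_n\le|b_j/D_{j-1}|=\gamma|b_j|^\gamma/|D_j|.$$
Since $|b_j|^{\gamma-1}=|D_j/(\gamma D_{j-1})|\ge C^{-j}$, we have $j\ge C^{-1}\log(1/R)$. Hence $r_n\le CR^{\gamma+\delta}$. These annuli contribute at most
$$\sum_{r_n\le CR^{\gamma+\delta}}Cn\,r_n^{\alpha-\sigma}\le CR^{(\gamma+\delta)(\alpha-2\sigma)}.$$
For small $\sigma$ this is $o(R^{d+\sigma})$, and (K3) finishes the proof. *QED.*

We use the theorem of Keller and Liverani [KL] in the following form. Suppose a family of operators containing $\mathcal P_0$ satisfies, with uniform constants and $\vartheta<1\le M$,
$$\|\mathcal P^n\phi\|_\infty\le CM^n\|\phi\|_\infty,\qquad \|\mathcal P^n\phi\|\le C\vartheta^n\|\phi\|+CM^n\|\phi\|_\infty.$$
Suppose $1$ is a simple eigenvalue of $\mathcal P_0$, with projection $\Pi_0$. Put $e=\sup_{\|\phi\|\le1}\|(\mathcal P-\mathcal P_0)\phi\|_\infty$. Then, for any small disc about $1$ and all sufficiently small $e$, the spectrum of $\mathcal P$ in that disc is one simple eigenvalue. Its projection $\Pi$ is uniformly bounded on $\mathcal B$, and $\|(\Pi-\Pi_0)\phi\|_\infty\le Ce^\delta\|\phi\|$.

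**Lemma 6.** *For $(c,t)$ near $(c_0,d)$ there is $\phi\ge0$ such that $\mathcal P_{c,t}\phi=\Lambda(c,t)\phi$ and*
$$\int\phi\,d\nu=1,\qquad\|\phi\|\le C,\qquad\|\phi-\phi_0\|_\infty\le C(|\varepsilon|+|t-d|)^\delta.$$

*Proof.* By Lemma 4(a), $e\le C(|\varepsilon|^\eta+|t-d|)$. By telescoping, $\mathcal P_{c,t}^n1\to\mathcal P_0^n1$ uniformly for each fixed $n$, as $(c,t)\to(c_0,d)$. The sequence $p_n$ is submultiplicative. Therefore $\limsup\Lambda(c,t)\le1$, and $p_n\le C(1.1)^n$ uniformly near $(c_0,d)$.

By (EQ 3.4), the theorem applies with $M=1.1$ and $\vartheta=0.55$. It gives an eigenvalue tending to $1$, so $\Lambda(c,t)\to1$. Since $\Lambda(c,t)$ is itself an eigenvalue, it must be that one. Take $\phi=\Pi\phi_0/\int\Pi\phi_0\,d\nu$. *QED.*

## §4 Asymptotics Of The Dimension

### §4.1 The proof of Theorem A, parts (1) and (2)

**Lemma A1.** *Suppose $(c,t)$ is near $(c_0,d)$. If $\Lambda(c,t)>1$, then $HD(c)>t$. If $\Lambda(c,t)<1$ and $c\in\mathcal{CE}(A,\lambda)$, then $HD(c)<t$.*

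*Proof.* Consider a chain of points of $X$ in which each step applies $f_c^{k_i}$ to a point of a retained piece $Z_i$. We claim that the product of the Euclidean derivatives is at least $1/C$. Steps from annuli have derivative at least one. If there is a step from a disc, take the last one. Its derivative is bounded below, and its starting point is bounded away from $0$. The earlier steps expand the singular metric, so their Euclidean product is also bounded below. This proves the claim.

Consequently, for $\phi\ge0$ and $0\le t_1\le t_2\le3$,
$$\mathcal P^n_{c,t_2}\phi\le C\,\mathcal P^n_{c,t_1}\phi,$$
where both sides are read as sums of nonnegative terms.

Suppose $HD(c)\le t$. Let $m$ be the conformal measure in (K5), and let $\phi$ be as in Lemma 6. By the last inequality and (EQ 3.2), $\Lambda^n\int\phi\,dm\le C\int\phi\,dm$ for all $n$. The function $\phi$ is positive on a fixed neighborhood of $0$. This neighborhood meets $J_c$, because it contains a repelling periodic point of $f$, which persists. So $\int\phi\,dm>0$ and $\Lambda\le1$.

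Suppose $c\in\mathcal{CE}(A,\lambda)$ and $HD(c)\ge t$. By (K2) applied to $c$, or by (K5), there is a non-atomic $HD(c)$-conformal measure $m$. No piece is discarded. Hence $1=\int\mathcal P^n_{c,HD(c)}1\,dm\le C\|\mathcal P_{c,t}^n1\|_\infty$, and $\Lambda\ge1$. *QED.*

The next lemma is the main computation.

**Lemma A2.** *For $\phi\in\mathcal B$ with $\|\phi\|\le1$,*
$$\int(\mathcal P_{c,d}\phi-\phi)\,d\nu=\gamma^{1-d}\phi(0)\,U(\tau\varepsilon)+O(|\varepsilon|^{\alpha+\delta}).$$

*Proof.* Put $r'=|\varepsilon|^{1+\eta}$. Five error terms will occur:
$$E_1=|\varepsilon|r^{\alpha-1-\sigma},\quad E_2=(r')^{\alpha-\sigma},\quad E_3=|\varepsilon|r^a(r')^{\alpha-1-\sigma},\quad E_4=r^{a+\alpha-\sigma},\quad E_5=r^{\beta/\gamma+\alpha-\sigma}.$$
At $\sigma=0$, their exponents in $|\varepsilon|$ exceed $\alpha$ by at least
$$\eta(1-\alpha),\qquad\eta\alpha,\qquad a-2\eta,\qquad a-2\eta,\qquad\beta/\gamma-2\eta,$$
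respectively. So each is $O(|\varepsilon|^{\alpha+\delta})$ when $\sigma$ is small.

By Lemma 4(c), the outer pieces contribute $O(E_1)$ and the inner annuli contribute $O(E_2)$.

For the middle annuli let $k=k_N$, $\xi=\sum_{N<n\le N'}\zeta_n$, and
$$\Psi(u)=\gamma^{-d}|u|^{-s}\sum_{z^\gamma=u}\xi(z)\phi(z).$$
This function is supported in $\{r'/C\le|u|\le r/16\}$. It satisfies $|\Psi|\le C|u|^{-s}$ and $|\nabla\Psi|\le C|u|^{-s-1}$. Since $|f'(z)|^{-d}=\gamma^{-d}|z^\gamma|^{-s}$, conformality gives
$$\int\xi\phi\,d\nu=\int\Psi(w-c_0)\,d\nu(w).$$

For $x\in B(c,r/8)$, the sum of the middle terms $T_n\phi$ takes the value $\Psi(x-c)|(f_c^{k-1})'(x)|^{-d}$ at the point $f_c^{k-1}(x)$. It vanishes at all other points. Write $x=h(w)$ as in Lemma 2, so that $f_c^{k-1}(x)=f^{k-1}(w)$. Conformality of $\nu$ under $f^{k-1}$ gives
$$\sum_{N<n\le N'}\int T_n\phi\,d\nu=\int_{B(c_0,r/4)}\Psi(h(w)-c)\,|h'(w)|^d\,d\nu(w).$$

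We replace $h(w)-c$ by $w-c_0-\tau\varepsilon$. The displacement is $O(|\varepsilon|r^a)$, which is much smaller than $r'$. So by (EQ 2.1) the error is $O(E_3)$. We then replace $|h'|^d$ by one, with error $O(E_4)$. Up to these errors, the middle annuli contribute
$$\int\big(\Psi(w-c_0-\tau\varepsilon)-\Psi(w-c_0)\big)\,d\nu(w).\tag{EQ 4.1}$$

Define radial functions by $\xi^+(z^\gamma)=1-\sum_{n>N}\zeta_n(z)$ and $\xi^-(z^\gamma)=\sum_{n>N'}\zeta_n(z)$ for $z\ne0$. Since $\phi$ is $\beta$-Hölder,
$$\Psi(u)=\gamma^{1-d}\phi(0)|u|^{-s}\big(1-\xi^+(u)-\xi^-(u)\big)+O\big(r^{\beta/\gamma}|u|^{-s}\mathbf 1_{|u|\le r}\big).$$
We insert this in (EQ 4.1) and apply (EQ 2.1).

- The term $1$ gives exactly $\gamma^{1-d}\phi(0)U(\tau\varepsilon)$.
- The function $|u|^{-s}\xi^+$ vanishes for $|u|\le r/C$ and has gradient $O(|u|^{-s-1})$. It gives $O(E_1)$.
- The function $\xi^-$ is supported in $|u|\le Cr'$. It gives $O(E_2)$.
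- The remainder gives $O(E_5)$. *QED.*

Now let $t$ be real with $|t-d|\le|\varepsilon|^{\alpha-2\sigma}$, and let $\phi$ be as in Lemma 6. Integrating the eigenvalue equation against $\nu$ gives
$$\Lambda(c,t)-1=\int(\mathcal P_{c,d}\phi-\phi)\,d\nu+\int(\mathcal P_{c,t}-\mathcal P_{c,d})\phi\,d\nu.$$
We have $\|\phi-\phi_0\|_\infty\le C|\varepsilon|^\delta$, with $\delta$ independent of the small number $\sigma$. By Lemma 4(a), Cauchy's estimate in $t$, and Lemma 5, the second integral is $(t-d)(-m_0\chi+O(|\varepsilon|^\delta))$. The first is given by Lemma A2, where $\phi(0)=m_0\rho+O(|\varepsilon|^\delta)$ and $|U(\tau\varepsilon)|\le C|\varepsilon|^{\alpha-\sigma}$. Taking $\sigma$ small, we find $\delta_1>0$ such that
$$\Lambda(c,t)-1=m_0\chi\,\big(\kappa U(\tau\varepsilon)-(t-d)\big)+O(|\varepsilon|^{\alpha+2\delta_1}).$$

The numbers $t_\pm=d+\kappa U(\tau\varepsilon)\pm|\varepsilon|^{\alpha+\delta_1}$ lie in the allowed range. For small $\varepsilon\ne0$ they satisfy $\Lambda(c,t_-)>1>\Lambda(c,t_+)$. Lemma A1 now proves (1) and (2). *QED.*

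### §4.2 Good parameters

**Lemma A3.** *There are $A_1$ and $\lambda_1>1$ such that every good parameter near $c_0$ lies in $\mathcal{CE}(A_1,\lambda_1)$.*

*Proof.* Let $c$ be good, $\omega=|\varepsilon|^{1+\eta}$ and $k=k_N$. Put $x_j=f_c^j(0)$, $\Delta_j=(f_c^j)'(c)$ and
$$V_j=r^{1-\beta/\gamma}\,|\Delta_{j-1}|\,|x_j|^{\beta-1}.$$
By Lemma 1, $V_k\ge C^{-1}k^{-2}(\ell/r^{1/\gamma})^\beta\ge r^{-a\beta/2}$.

Since $k_n\le Cn$, we can choose $\lambda_1\in(1,\min(\lambda,2)]$ and $C_2$, independent of $\varepsilon$, such that $V_k\ge\lambda_1^k$ and, for $z$ in any outer piece $Z_i$,
$$\|Df_c^{k_i}(z)\|\ge\lambda_1^{k_i},\qquad |(f_c^m)'(f_c(z))|\ge\lambda_1^m/C_2\quad(0\le m<k_i).$$
Call a time $j\ge k$ *regular* if $V_j\ge\lambda_1^{j-k}V_k$ and $|\Delta_m|\ge\lambda_1^{m-k}V_k/C_2$ for $k\le m<j$. The time $k$ is regular.

Suppose $j$ is regular and $x_j\in X$. By Lemma 1(c) and regularity, uniformly in $j$ as $\varepsilon\to0$,
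$$\partial_cx_j=\Delta_{j-1}\sum_{m<j}1/\Delta_m=(\tau+o(1))\Delta_{j-1}.$$

The function $G(c')=\lim\gamma^{-n}\log|f_{c'}^n(0)|$ is positive and harmonic on $B(c,\omega)$, and $\gamma^jG(c')=\log^+|f_{c'}^j(0)|+O(1)$. By Harnack's inequality, $|f_{c'}^j(0)|<C$ on $B(c,\omega/2)$. Also $f_{c'}^j(0)\neq0$ outside $\mathcal M$. So $\log(C/|f_{c'}^j(0)|)$ is positive and harmonic on $B(c,\omega/2)$. The gradient estimate at the center, together with (K4), gives
$$|\Delta_{j-1}/x_j|\le C\omega^{-1}\log(C/|x_j|).$$
If $|x_j|\le r^{1/\gamma}$, this yields $V_j\le C(r/\omega)\log(1/r)\le r^{-3\eta}<V_k$, a contradiction.

Thus $|x_j|>r^{1/\gamma}$. It follows that $x_j$ lies in an outer piece $Z_i$, and that
$$|\Delta_j|=\gamma V_j\,(|x_j|/r^{1/\gamma})^{\gamma-\beta}\ge V_j.$$
Hence $j+k_i$ is regular.

The critical orbit escapes, so we reach a regular $j$ with $x_j\notin X$. Again $|\Delta_j|\ge V_j$, and every later step multiplies the derivative by at least $6$. So $|\Delta_m|\ge\lambda_1^m/C_2$ for all $m\ge k$. The times $m<k$ are covered by Lemma 1(a). *QED.*

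**Lemma A4.** *If $c\in\mathcal M$ is near $c_0$, then $\operatorname{dist}(c_0+\tau\varepsilon,J)\le|\varepsilon|^{1+\eta}$.*

*Proof.* Let $e$ be the maximum of $\operatorname{dist}_\beta(\cdot,J)$ on $K_c$, attained at $z$. By upper semicontinuity of filled Julia sets, $e\to0$ as $\varepsilon\to0$. We first show that $e\le Cr^{\beta/\gamma}$.

Since $0\in J$, we have $e\le|z|^\beta/\beta$. So we may assume $|z|>r^{1/\gamma}$. Then $z$ lies in an outer piece $Z_i$. By (EQ 3.3) there is $z'$ with $f^{k_i}(z')=f_c^{k_i}(z)$ and $|z'-z|\le C|\varepsilon||z|^{1-\gamma}$. In particular, $|z'-z|=o(|z|)$ and $\operatorname{dist}_\beta(z,z')\le r^{\beta/\gamma}$.

Join the point $f^{k_i}(z')\in K_c$ to $J$ by a path of singular length at most $e$. Lift this path by $f^{k_i}$, starting at $z'$. While the lift stays in $\hat Z_i$, its length is at most $e/2$. If $Z_i$ is a disc, the lift cannot leave $\hat Z_i$, because $e$ is small. If $Z_i$ is an annulus, the choice of $n_0$ bounds the length by $\beta e/100\le|z|^\beta/100$, and again the lift cannot leave. So it ends in $J$, and $e\le e/2+r^{\beta/\gamma}$. This proves the bound on $e$.

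Now take $k=k_N$, with $\ell$ as in Lemma 1, and let $x=f_c^{k-1}(c)\in K_c$. By Lemma 1(b), $|x|\le Ck^2\ell$ and $\operatorname{dist}_\beta(x,J)\le Cr^{a\beta}\ell^\beta$. A shortest path from $x$ to $J$ therefore stays in $B(0,Ck^2\ell)$. Hence $\operatorname{dist}(x,J)\le Ck^2r^{a\beta}\ell$.

By Lemma 2, $x=f^{k-1}(w)$ for a point $w=c_0+\tau\varepsilon+O(|\varepsilon|r^a)$. Pulling back with Lemma 1(a), we get $\operatorname{dist}(w,J)\le Ck^2r^{1+a\beta}$. Both errors are $o(|\varepsilon|^{1+\eta})$. *QED.*

Lemma A3 and part (2), applied with $A_1$ and $\lambda_1$, prove (EQ 1.1) for good parameters. Applying Lemma A4 to a nearest point of $\mathcal M$, we see that
$$c\text{ is not good}\quad\Longrightarrow\quad\operatorname{dist}(c_0+\tau\varepsilon,J)\le C|\varepsilon|^{1+\eta}.\tag{EQ 4.2}$$
The area estimate in (3) follows from (EQ 2.3) and (K4). This completes the proof of Theorem A.

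### §4.3 The proof of Theorem B

Theorem A(1) bounds the infimum from below. By Theorem A(3), every point of $\overline{B(c_0,R)}$ is within distance $CR^{1+\delta}$ of a good parameter in that disc. Together with (EQ 1.1) and (EQ 2.2), this gives the first equality.

Put $W(R)=-\min_{|v|\le R}U(v)\ge0$. It remains to show that $W(R)=R^{\alpha+o(1)}$. The upper bound is (EQ 2.2).

For the lower bound, let $P_u$, for $u>0$, be the probability measure on $\mathbb C$ with density proportional to $u^{2-s}(u^2+|v|^2)^{s/2-2}$. We use the classical identity
$$\int|x-v|^{-s}\,dP_u(v)=(u^2+|x|^2)^{-s/2}.$$
For $u=1$, it says that the spherical average of the chordal distance to $x$, raised to the power $-s$, is the same for every $x$, including $x=\infty$. The general case follows by scaling.

By Fubini's theorem and (K3),
$$\int U\,dP_u=\int\Big((u^2+|w-c_0|^2)^{-s/2}-|w-c_0|^{-s}\Big)d\nu\le-(1-2^{-s/2})\,u^{-s}\nu(B(c_0,u))\le-u^{\alpha+\sigma}/C.$$
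By (EQ 2.2), the integral of $|U|$ over $|v|>R$ is at most $Cu^\alpha(u/R)^{2-d}R^{-\sigma}$. Therefore
$$W(R)\ge u^\alpha\big(u^\sigma/C-C(u/R)^{2-d}R^{-\sigma}\big).$$
Take $u=R^{1+4\sigma/(2-d)}$ with $\sigma$ small. The bracket is at least $R^{2\sigma}/C-CR^{3\sigma}$. Since $\sigma$ is arbitrary, the theorem follows. *QED.*

### §4.4 The proof of Theorem C

The cycle is repelling, so $c_0$ is a Collet–Eckmann parameter. Let $f^l(c_0)$ have period $p$. The germ $f^{-l}\circ f^p\circ f^l$ fixes $c_0$ with multiplier $\Theta$. Let $\varphi$ linearize it, with $\varphi(c_0)=0$ and $\varphi'(c_0)=1$.

The measure $\tilde\nu=\varphi_*(|\varphi'|^d\nu)$ satisfies $\tilde\nu(\Theta E)=|\Theta|^d\tilde\nu(E)$ near $0$. We extend it to $\mathbb C$ by this rule and put
$$\tilde U(v)=\int\big(|x-v|^{-s}-|x|^{-s}\big)\,d\tilde\nu(x).$$
The integral converges at infinity because $\alpha<1$. We have $\tilde U(\Theta v)=|\Theta|^\alpha\tilde U(v)$. The estimates (EQ 2.1) and (EQ 2.2) hold for $\tilde\nu$ and $\tilde U$ when the centers and radii are bounded.

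Let $v'=\varphi(c_0+v)=v+O(v^2)$ and $B=B(c_0,|v|^{1-\eta})$. We compare $U(v)$ with $\tilde U(v')$. By (EQ 2.1), the parts of the two integrals outside $B$ and $\varphi(B)$ are $O(|v|^{1+(1-\eta)(\alpha-1-\sigma)})$. On $B$, the substitution $x=\varphi(w)$ changes each of the two kernels by a factor $1+O(|v|^{1-\eta})$. This costs $O(|v|^{(1-\eta)(1+\alpha-\sigma)})$. Finally, $\tilde U(v')-\tilde U(v)=O(|v|^{2(\alpha-\sigma)})$. Hence
$$U(v)=\tilde U(v)+O(|v|^{\alpha+\delta}).$$

Put $S(\varepsilon)=\kappa\tilde U(\tau\varepsilon)/|\varepsilon|^\alpha$. If $S\ge0$, then $W(R)=O(R^{\alpha+\delta})$, contrary to §4.3. So $\min S<0$. The minimum is attained in every annulus $R/|\Theta|\le|\varepsilon|\le R$, which gives the last assertion. *QED.*

### §4.5 The proof of Theorem D

Let $\delta_0\le1$ be an exponent for which (EQ 1.1) holds at good parameters. Take $\eta'$ much smaller than $\eta$ and $\delta_0$. Let $\omega=|\varepsilon|^{1+2\eta'}$ and $B=B(c,\omega)$.

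For $c'\in B$, the point $c_0+\tau(c'-c_0)$ is at distance at least $\omega$ from $J$. So $c'$ is good, by (EQ 4.2). Put $F(c')=1/(d+\kappa U(\tau(c'-c_0)))$. On $B$ we have $1/HD=F+O(|\varepsilon|^{\alpha+\delta_0})$. By (EQ 2.1), the second derivatives of $F$ are $O(|\varepsilon|^{\alpha-\sigma}\omega^{-2})$.

We now use an observation of Ransford [Ra]. Transport the invariant measure of full dimension on $J_c$ by the holomorphic motion over $B$. Let $H(c')$ be its Lyapunov exponent divided by its entropy. Then $H$ is harmonic, $H\ge1/HD$ on $B$, and equality holds at $c$. Since $HD$ is real analytic outside $\mathcal M$ (see [PU]), we have $\nabla H(c)=\nabla(1/HD)(c)$.

The harmonic function $H-1/d+C|\varepsilon|^{\alpha-\sigma}$ is positive on $B$, and it is $O(|\varepsilon|^{\alpha-\sigma})$ at the center. So the second derivatives of $H$ are also $O(|\varepsilon|^{\alpha-\sigma}\omega^{-2})$ on $B(c,\omega/2)$.

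We have $H-F\ge(H-F)(c)-C|\varepsilon|^{\alpha+\delta_0}$ on $B$. Apply Taylor's formula with a step of length $|\varepsilon|^{1+\delta_0/2}$ against the gradient. This gives
$$|\nabla(H-F)(c)|\le C|\varepsilon|^{\alpha-1+\delta_0/2-4\eta'-\sigma}.$$
Multiply by $HD(c)^2$. Since $HD(c)F(c)=1+O(|\varepsilon|^\alpha)$ and $|\nabla U|\le C\omega^{\alpha-1-\sigma}$, the theorem follows. *QED.*

### §4.6 Typical parameters and the parameter $-2$

*Proof of Corollary 1.* Almost every ray lands at a Collet–Eckmann parameter ([GSw1], [Sm]). Let $\Phi$ be the conformal map from the exterior of the unit disc onto $\mathbb C\setminus\mathcal M$. By Makarov's theorem [Ma], $|\Phi'(xe^{i\theta})|=(x-1)^{o(1)}$ as $x\downarrow1$, for almost every $\theta$.

Put $R=|c-c_0|$. By Koebe's theorem, $B_c$ has radius $R^{1+o(1)}$ along such a ray. So all its points are good. This gives (EQ 1.1), and the upper bound follows from (EQ 2.2).

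Fix a small $\eta''>0$. By (EQ 2.3), $B_c$ contains a closed disc of radius $R^{1+\eta''}$ on which $c_0+\tau\varepsilon\notin J$. There the Laplacian of $U$ is
$$s^2\int|w-c_0-\tau\varepsilon|^{-s-2}\,d\nu\ge R^{\alpha-2+\sigma}/C.$$
So the mean of $U(\tau\varepsilon)$ over the boundary circle exceeds its value at the center by at least $R^{\alpha+2\eta''+\sigma}/C$. For small $\eta''$ and $\sigma$, this dominates the error in (EQ 1.1). The lower bound follows. *QED.*

*Proof of Corollary 2.* By [AM], almost every non-hyperbolic parameter in $[-2,1/4]$ lies in one of the sets $\mathbb R\cap\mathcal{CE}(n,1+1/n)$. Almost every point of each of these sets is a density point of it. Apply Theorem A(2). *QED.*

*Proof of Proposition 1.* Here $d=1$, $\nu=dx/4$ and $\mu=dx/(\pi\sqrt{4-x^2})$ on $[-2,2]$. So $\rho=2/\pi$, $\chi=\log2$ and $\tau=1-\sum_{n\ge1}4^{-n}=2/3$. Therefore
$$\kappa U(\tau\varepsilon)=\frac\Omega2\sqrt{|\varepsilon|}\int_0^\infty\big(|x-e^{i\theta}|^{-1/2}-x^{-1/2}\big)\,dx+O(|\varepsilon|).$$
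The integral equals $2$ for $\theta=0$ and $-2$ for $\theta=\pi$. For $0<\theta<\pi$, substitute $x=\cos\theta-\sin\theta\cot u$ in the first term, and use
$$\frac d{du}\Big(\frac{-2\cos u}{\sqrt{\sin u}}\Big)=(\sin u)^{-3/2}+(\sin u)^{1/2}.$$
This gives the stated formula, whose angular factor is the one in [Ja].

If $c\in\mathcal M$, then by Lemma A4 the point $\tau\varepsilon$ is within $|\varepsilon|^{1+\eta}$ of the positive real axis. The last assertion follows from (EQ 2.2) and Theorem A(2). *QED.*
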